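\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notations}[theorem]{Notations}

\newcommand{\oc}{\mathcal{O}}
\newcommand{\nc}{\mathcal{N}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hY}{\widehat{Y}}
\newcommand{\hZ}{\widehat{Z}}

\begin{document}

\title[Homotopy complex projective spaces]
{Algebraic models of homotopy complex projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $n\geq 3$, every closed topological manifold with
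the homotopy type of the complex projective $n$-space is homeomorphic
to a normal complex projective variety. The models are weighted
complete intersections of codimension at most two, whose surgery
invariants are prescribed by means of periods of modular units.
\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Hirzebruch and Kodaira \cite{HK}, completed by
Yau \cite{Yau}, says that a compact K\"ahler manifold homeomorphic to
$\Proj^n=\Proj^n(\C)$ is biholomorphic to it. By a {\it homotopy
$\Proj^n$} we mean a closed topological manifold which is homotopy
equivalent to $\Proj^n$. For $n\geq 3$ there are infinitely many of
them. Sullivan \cite{Sullivan} classified them by their splitting
invariants $s_1,\dots,s_{n-1}$, where $s_k\in\Z/2$ for $k$ odd and
$s_k\in\Z$ for $k$ even. Apart from $\Proj^n$, none of them is known
to be K\"ahler. In low dimension Libgober and Wood proved the
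following (\cite{LW}, see also \cite{Debarre}):

\begin{theorem}\label{known}
If $n\leq 6$, a compact K\"ahler manifold homotopy equivalent to
$\Proj^n$ is biholomorphic to $\Proj^n$.
\end{theorem}

On the other hand, Brieskorn \cite{Brieskorn} discovered that a
singular normal variety can be a topological manifold, and Kuiper
\cite{Kuiper} used this to give algebraic equations for some
nonsmoothable manifolds. Libgober \cite{Libgober} and Barthel and
Dimca \cite{BD} constructed singular hypersurfaces with the homology
groups of $\Proj^n$, though not with its cohomology ring. Greb,
Kebekus and Peternell (\cite{GKP}, \S 4) studied how much of the
rigidity of $\Proj^n$ persists for varieties with klt singularities.
This leaves the realization problem: {\it which homotopy $\Proj^n$'s
are homeomorphic to projective varieties?} As far as we know, it has
not been settled for any $n\geq 3$. We give a complete answer:

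\begin{theorem}\label{main}
Let $n\geq 3$. Every homotopy $\Proj^n$ is homeomorphic to a normal
complex projective variety, and in fact to infinitely many pairwise
non-isomorphic ones. They can be chosen to be weighted complete
intersections of codimension at most two.
\end{theorem}

Our models are defined by an equation
$$x^2+y^b=z_0^{\,2b-dm}F^m,$$
where $F$ is a form of degree $d$ in the remaining variables. Adding
$x^2+y^b$ to a function is a familiar way of producing homology
spheres (\cite{Milnor}, \S\S 8--9, \cite{KN}), and the double
suspension theorem then shows that these varieties are topological
manifolds. The Kervaire invariants can be adjusted through the
singularities of $F$. The signature invariants are harder to control,
because the degree of the equation has to be exactly $2b$, so that a
more complicated $F$ forces a larger $b$. We therefore fix $F$ and
let $m$ and $b$ vary. As for Brieskorn manifolds \cite{HZ}, the
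signatures are then given by sums of Dedekind type.

To describe them, for $0<\rho<\frac12$ let $\theta_\rho$ be the odd
function of period $1$ which equals $0$ on $[0,\rho)$ and $1$ on
$(\rho,\frac12)$. For a rational number $\kappa$ with odd denominator
$b>0$, set
$$N_\rho(\kappa):=\sum_{i=1}^{(b-1)/2}\theta_\rho(2i\kappa).$$
We only use rational $\rho$ with even denominator, so that
$\theta_\rho$ is never evaluated at a jump.

\begin{question}
{\it To what extent can one prescribe finitely many of the integers
$N_\rho(\kappa)$, if $\kappa$ is confined to a small interval and its
denominator to a congruence class?}
\end{question}

The technical core of the paper is the following answer.

\begin{theorem}\label{maintech}
Let $S\subset(0,\frac12)$ be a finite set of rational numbers whose
denominators are congruent to $2$ modulo $4$. Let $\kappa$ be a
rational number with odd denominator $b$, let $M>0$ be an even
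integer, and let $I\subset\R$ be a nonempty open interval. Then for
every $(a_\rho)\in\Z^S$ there is a rational number $\kappa'\in I$,
with denominator $b'\equiv\pm b\pmod M$, such that
$$N_\rho(\kappa')=N_\rho(\kappa)+2a_\rho\qquad\text{for all }\rho\in S.$$
\end{theorem}

\begin{remark}
The condition $n\geq 3$ in Theorem \ref{main} cannot be dropped.
Freedman \cite{Freedman} constructed a homotopy $\Proj^2$ with nonzero
Kirby--Siebenmann invariant. It is not homeomorphic to a variety,
because varieties can be triangulated, and a triangulated
$4$-manifold is PL by the Poincar\'e conjecture. We also point out
that our models have non-isolated singularities, and we do not claim
that they are klt.
\end{remark}

\section{Some preliminary facts}

\begin{notations}\label{basic}
(i) Varieties are complex and carry the Euclidean topology.
Coefficients are in $\Z$ if not specified. We write
$e(t)=\exp(2\pi i t)$.

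\medskip
(ii) {\it Homology manifolds}. A variety of pure dimension $m$ is a
homology manifold if the link of each point has the integral homology
of $S^{2m-1}$. We will use the following facts.

\smallskip\noindent
a) The link of any point of an $m$-dimensional local complete
intersection (l.c.i.) is $(m-2)$-connected \cite{Hamm}.

\smallskip\noindent
b) A polyhedral homology manifold of real dimension $\geq 5$, whose
vertices have simply connected links, is a topological manifold
(\cite{Cannon}, \cite{Edwards}, \cite{GS}). So, by a), {\it an l.c.i.
homology manifold of complex dimension $\geq 3$ is a topological
manifold}.

\smallskip\noindent
c) Let $V$ be a compact Whitney stratified set, and
$\ell:V\to\R^c$ a smooth map which is submersive on the strata along
$\ell^{-1}(0)$. By Thom's first isotopy lemma,
$\ell^{-1}(B)\cong\ell^{-1}(0)\times B$ over a small ball $B$
(\cite{GM}, Part I, \S 1.5). Suppose a compact Lie group acts smoothly
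on these data, and orthogonally on $\R^c$. Then the homeomorphism can
be chosen equivariant: take invariant control data \cite{PW}, average
the lifts of the constant vector fields, and integrate along rays.

\medskip
(iii) {\it Splitting invariants}. Let $X$ be a homotopy $\Proj^n$,
$n\geq 3$, with a generator $h$ of $H^2(X)$. Then $h$ determines an
orientation and a homotopy equivalence $X\to\Proj^n$. For
$1\leq k\leq n-1$, $s_k(X)$ is the surgery obstruction of the normal
map $W\to\Proj^k$, where $W$ is a transverse preimage of $\Proj^k$.
For $k$ odd it is the Arf invariant of the quadratic form on the
surgery kernel. For $k$ even it is given by
\begin{equation}\label{splitting}
8s_k(X)+1=\int_X\tanh(h)^{n-k}L(X).
\end{equation}
Two homotopy $\Proj^n$'s with the same splitting invariants are
homeomorphic (\cite{Sullivan}; \cite{Wall}, \S 14C; see \cite{KS} and
\cite{MM} for the topological category).

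\medskip
(iv) {\it The motivic $L$-class}. For a variety $V$ set
$$\chi_1(V):=\sum_{i,q}(-1)^{i+q}\dim{\rm Gr}_F^qH^i_c(V;\C).$$
This is additive and multiplicative, and $\chi_1(\C)=-1$. By
\cite{BSY} there are homomorphisms
$T:K_0({\rm Var}/V)\to H^{BM}_{\bullet}(V;\Q)$, commuting with proper
push-forward, such that $T(V):=T[{\rm id}_V]$ equals $L(V)\cap[V]$
for $V$ smooth. For a smooth morphism $\pi:V'\to V$ one has
$T(V')=L(T_\pi)\cap\pi^*T(V)$.

Assume $V$ is projective, and let $V_c$ be the intersection of $c$
general members of a base point free linear system $|H|$. For any
variety $V'$ over $V$ we have
\begin{equation}\label{virtual}
\int_V\tanh(H)^c\cap T[V'\to V]=\chi_1(V'\times_VV_c).
\end{equation}
Indeed, by additivity we may assume $V'$ smooth and projective, and
then this is Hirzebruch's formula for the signature of a smooth
complete intersection.
\end{notations}

The next lemma is a variant of Milnor's criterion (\cite{Milnor},
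Theorem 8.5).

\begin{lemma}\label{suspension}
Let $V$ be a variety which is a homology manifold, $f$ a regular
function on $V$, and $b\geq 3$ an odd integer. Assume that, at each
zero of $f$, the monodromy on the cohomology of the Milnor fibre has
finite order prime to $2b$. Then $\{x^2+y^b=f\}\subset V\times\C^2$
is a homology manifold.
\end{lemma}

\begin{proof}
Where $(x,y)\neq 0$ the hypersurface is smooth over $V$. So consider a
point with $x=y=f=0$. Let $\tau_1$ be the monodromy of $f$ there, and
$N$ its order. The monodromy $\tau_2$ of $x^2+y^b$ acts on
$\Z^{b-1}$, with characteristic polynomial
$\Delta(t)=(t^b+1)/(t+1)$.

By the Sebastiani--Thom isomorphism \cite{Massey}, the monodromy of
$x^2+y^b-f$ on the reduced cohomology of its Milnor fibre is
$\tau=\tau_1\otimes\tau_2$. Since $N$ is prime to $2b$, also
$\tau_2^N$ has characteristic polynomial $\Delta$. As $\Delta(1)=1$,
the map $\tau^N-1=1\otimes(\tau_2^N-1)$ is invertible, and hence so
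is $\tau-1$.

Let $\Sigma$ be the link of the point in $V\times\C^2$, and
$K\subset\Sigma$ its link in the hypersurface. By the Wang sequence,
$\Sigma-K$ has the homology of a circle. By Alexander duality, $K$ has
the homology of a sphere of codimension two in $\Sigma$.
\end{proof}

\begin{example}\label{eight}
Suppose a circle acts on $V$ fixing a point, and $f$ is homogeneous
of degree $N>0$. Then the order of the monodromy at that point divides
$N$. For $f=z_1z_2^5$ on $\C^2$ we may take $N=1$ along $z_1=0$, and
$N=5$ along $z_2=0$. Therefore the threefold
$$\widehat S:=\{\xi^2+\eta^3=z_1z_2^5\}\subset\C^4$$
is a homology manifold.
\end{example}

The following is essentially a special case of the main result of
\cite{FP}. We include the short proof, since we need the $L$-class of
the topological tangent bundle.

\begin{lemma}\label{Lclass}
If an l.c.i. projective variety $X$ is a homotopy $\Proj^n$, then
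$T(X)=L(X)\cap[X]$.
\end{lemma}

\begin{proof}
Let $W$ be the intersection of $c$ general members of a very ample
system $|H|$. A neighbourhood of $W$ is homeomorphic to the total
space of $H^{\oplus c}|_W$ (\cite{GM}, Part I, \S 1.11). Thus $W$ is
an l.c.i. homology manifold, and $W\times\Proj^4$ is a topological
submanifold of $X\times\Proj^4$ with normal bundle $H^{\oplus c}$. The
signature theorem gives ${\rm sign}(W)=\int_X\tanh(H)^cL(X)$.

The cohomology of $W$ equals its intersection cohomology, so the
Hodge--Riemann relations \cite{Saito} give ${\rm sign}(W)=\chi_1(W)$.
We conclude by (\ref{virtual}), because the classes $\tanh(H)^c$ span
$H^\bullet(X;\Q)$.
\end{proof}

Next we need a version of Levine's formula for the Arf invariant
\cite{Levine}.

\begin{lemma}\label{arf}
Let $K$ be a lattice with a unimodular alternating form $\lambda$ and
a quadratic refinement $q:K\to\Z/2$. Let $\sigma$ be an automorphism
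preserving both, with characteristic polynomial
$(1+t+\dots+t^{b-1})^r$, $b$ odd. Then ${\rm Arf}(q)=0$ if and only if
$b^r\equiv\pm1\pmod 8$.
\end{lemma}

\begin{proof}
We have $\det(1-\sigma)=b^r$ and $\det(1+\sigma)=1$. So $1-\sigma$ is
invertible over the $2$-adic integers. From
$q(w-\sigma w)\equiv\lambda(w,\sigma w)=\lambda(w-\sigma w,w)$ we see
that $q$ is the reduction of the $2$-adic quadratic form
$v\mapsto\lambda(v,(1-\sigma)^{-1}v)$. Its polar form is
$\lambda(v,(1+\sigma)(1-\sigma)^{-1}v')$, of determinant $b^{-r}$.
A nonsingular quadratic form over the $2$-adic integers is an
orthogonal sum of planes $st$ and $s^2+st+t^2$. These have
determinants $-1$ and $3$, and Arf invariants $0$ and $1$.
\end{proof}

\begin{notations}\label{twisted}
Let $g$ be an invertible regular function on a variety $U$, and let
$\alpha=a/N$ be a rational number. We define $\chi_1(U,g^\alpha)$ by
the same formula as $\chi_1$, using the eigenspace of
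$H^\bullet_c(\{w^N=g\};\C)$ on which $\mu_N$ acts as it does on $w^a$.
This is additive in $U$. If $U=\overline U-B$, with $\overline U$
smooth projective and $B$ a simple normal crossing divisor, then
(\cite{EV}, \S 3)
\begin{equation}\label{log}
\chi_1(U,g^\alpha)=\sum_q\chi\bigl(\overline U,\,
\Omega^q(\log B)\otimes\oc(\lceil\alpha\,{\rm div}\,g\rceil-B)\bigr).
\end{equation}
The right hand side makes sense for real $\alpha$, and is a step
function of period $1$. It can jump only where
$\alpha\,{\rm ord}_E(g)\in\Z$ for some component $E$ of $B$ with
${\rm ord}_E(g)\neq 0$.
\end{notations}

\begin{lemma}\label{gcd}
Let $p$ be an odd prime and $j$ an odd positive integer. Let
$V\subset\Proj^{j-1}$ be a smooth hypersurface of degree $p$ (empty if
$j=1$). For $1\leq r\leq p-1$ set
$$A_r:=\sum_q\chi\bigl(\Proj^{j-1},\Omega^q(\log V)(-r)\bigr).$$
Then $A_r=A_{p-r}$, and the greatest common divisor of the $A_r$ is a
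power of $p$.
\end{lemma}

\begin{proof}
The symmetry is Serre duality, since $j-1$ is even. In
$K(\Proj^{j-1})\otimes\Q=\Q[t]/(1-t)^j$, with $t=[\oc(-1)]$, we have
$[\Omega^1(\log V)]=jt-t^p$. Hence
$\sum_q[\Omega^q(\log V)]=(1+t)^j/(1+t^p)$. The Euler characteristic
of a class $P(t)$ is $-{\rm Res}_{t=1}\,P(t)\,dt/(t(1-t)^j)$. Setting
$u(t)=(1+t)/(1-t)$, the residue theorem gives
$$A_r=-{\rm Res}_{t=1}\frac{t^{r-1}u(t)^j}{1+t^p}\,dt
=-\frac1p\sum_{\zeta^p=-1}\zeta^ru(\zeta)^j.$$
The last sum vanishes for $r=0$, because $u(\zeta^{-1})=-u(\zeta)$.
By Fourier inversion, $\sum_{r=1}^{p-1}A_r\zeta^{-r}=-u(\zeta)^j$
whenever $\zeta^p=-1$. For $\zeta=-e(1/p)$ the cyclotomic integer
$u(\zeta)$ has norm $p$, and the statement follows.
\end{proof}

\section{Proof of Theorem \ref{maintech}}

\begin{notations}
For $\tau$ in the upper half plane set $q=e(\tau)$. For $\rho\in S$
define, with principal logarithms,
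\begin{gather*}
\Lambda_\rho(z):=2\log(1+z)-\log(1-e(\rho)z)-\log(1-e(-\rho)z),\\
H_\rho(\tau):=\sum_{\nu\geq1}(-1)^\nu\Lambda_\rho(q^\nu),
\qquad u_\rho:=\exp H_\rho.
\end{gather*}
For rational $0<\rho<1$, the Siegel functions are, up to nonzero
constants,
\begin{align*}
g_{0,\rho}(\tau)&=q^{1/12}\prod_{\nu\geq1}(1-e(\rho)q^\nu)(1-e(-\rho)q^\nu),\\
g_{\rho,0}(\tau)&=q^{(\rho^2-\rho+1/6)/2}
\prod_{\nu\geq0}(1-q^{\nu+\rho})(1-q^{\nu+1-\rho}).
\end{align*}
They are modular functions for a congruence subgroup, and
$g_{0,\rho}(-1/\tau)$ is a constant multiple of $g_{\rho,0}(\tau)$
(\cite{KL}, Chapter 2, \S 1). Up to a constant,
\begin{equation}\label{unit}
u_\rho(\tau)=\left(\frac{g_{0,1/2}(2\tau)}{g_{0,\rho}(2\tau)}\right)^2
\frac{g_{0,\rho}(\tau)}{g_{0,1/2}(\tau)}.
\end{equation}
So there is a multiple $M'$ of $M$ such that all the $u_\rho$ are
invariant under the principal congruence subgroup
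$\Gamma:=\Gamma(M')$. We get a homomorphism
$$\omega=(\omega_\rho):\Gamma\to\Z^S,\qquad
H_\rho(\gamma\tau)=H_\rho(\tau)+2\pi i\,\omega_\rho(\gamma).$$
\end{notations}

The first step uses the $q$-expansion argument of Kubert and Lang
(\cite{KL}, Chapter 4).

\begin{proposition}\label{onto}
The homomorphism $\omega$ is surjective.
\end{proposition}

\begin{proof}
If not, there are a prime $l$ and integers $c_\rho$, not all divisible
by $l$, such that $\sum c_\rho\omega_\rho\equiv0\pmod l$. Then
$w:=\exp(\frac1l\sum c_\rho H_\rho)$ is $\Gamma$-invariant. It is
holomorphic on the upper half plane, and it is meromorphic at the
cusps because $w^l$ is. As $\Gamma$ is normal in $SL_2(\Z)$, the same
holds for $w(-1/\tau)$.

By (\ref{unit}), up to a constant and a power of $q$, the function
$w(-1/\tau)$ equals
$$\Phi=\prod_{\nu\in\frac1N\Z,\ \nu>0}(1-q^\nu)^{c(\nu)/l}\in\Q[[q^{1/N}]]$$
for some $N$ and some integers $c(\nu)$. The factors of (\ref{unit})
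with argument $2\tau$ become $g_{1/2,0}(\tau/2)$ and
$g_{\rho,0}(\tau/2)$. They contribute only to those $\nu$ whose
denominator is divisible by $4$. Looking at the other two factors, we
find $c(\rho)=c_\rho$ for each $\rho\in S$.

Multiplying $w(-1/\tau)$ by a power of the discriminant gives a cusp
form for $\Gamma$. Hence $\Phi$ has bounded denominators
(\cite{Shimura}, Theorem 3.52). Since $\Phi^l$ has integer
coefficients, so does $\Phi$, by Gauss' Lemma. By induction on $\nu$,
all the exponents $c(\nu)/l$ are then integers. So $l$ divides every
$c_\rho$, a contradiction.
\end{proof}

The second step is the analogue of Dedekind's computation of the
boundary values of $\log\eta$.

\begin{proposition}\label{limit}
Let $\kappa$ be a rational number with odd denominator $b$. Then
${\rm Im}\,H_\rho(\kappa+i\delta)$ tends to $\pi N_\rho(\kappa)$ as
$\delta\to0$ in the sector $|\arg\delta|\leq\pi/4$.
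\end{proposition}

\begin{proof}
For $1\leq a\leq b$ set $f_a(s):=\Lambda_\rho(e(a\kappa)e^{-2\pi s})$.
Since $a\kappa$ has odd denominator, $f_a$ extends holomorphically
across $s=0$. In the sector it decays exponentially, together with its
derivatives. As $b$ is odd,
$$H_\rho(\kappa+i\delta)=\sum_{a=1}^b(-1)^a\sum_{k\geq0}(-1)^kf_a(s_k),
\qquad s_k=(a+kb)\delta.$$
The inner sum equals
$$\frac12f_a(s_0)+\frac12\sum_{k\geq0}
\bigl(f_a(s_{2k})-2f_a(s_{2k+1})+f_a(s_{2k+2})\bigr)
=\frac12f_a(0)+O(|\delta|).$$
For $0<t<1$ we have ${\rm Im}\log(1-e(t))=\pi(t-\frac12)$, whence
${\rm Im}\,\Lambda_\rho(e(t))=\pi\theta_\rho(t)$. So the limit is
$\frac\pi2\sum_{a=1}^b(-1)^a\theta_\rho(a\kappa)$. The term $a=b$
vanishes, and the terms $a$ and $b-a$ are equal. Keeping the even
values of $a$, we get $\pi N_\rho(\kappa)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintech}]
For $\gamma\in\Gamma$, the number $\gamma\kappa$ is rational with
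denominator congruent to $\pm b$ modulo $M'$. Moreover $\gamma$ maps
the vertical ray at $\kappa$ to an arc with vertical tangent at
$\gamma\kappa$. By Proposition \ref{limit},
$$N_\rho(\gamma\kappa)=N_\rho(\kappa)+2\omega_\rho(\gamma).$$
By Proposition \ref{onto} we may choose $\gamma$ with
$\omega(\gamma)=(a_\rho)$.

It remains to move $\gamma\kappa$ into $I$. The translation by $M'$
lies in $\ker\omega$, and so do its conjugates in $\Gamma$. The orbit
$\Gamma\infty$ is dense in $\Proj^1(\R)$, so one of these conjugates,
say $\beta$, has its fixed point in $I$. Since $\beta$ is parabolic,
$\kappa':=\beta^r\gamma\kappa$ lies in $I$ for $r\gg0$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{notations}\label{models}
(i) {\it The base}. Fix $n\geq3$. Let $R$ be one of the graded rings
$$\text{(I)}\ \ \C[z_1,\dots,z_{n-1}],\qquad
\text{(II)}\ \ \C[z_1,\dots,z_{n-2},\xi,\eta]/(\xi^2+\eta^3-z_1z_2^5),$$
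where $\deg z_i=1$, $\deg\xi=3$, $\deg\eta=2$. Case (II) is allowed
only for $n\geq4$. Let $\hY$, $\hZ$ be the spectra of $R$ and
$R[z_0]$, with $\deg z_0=1$, and let $Y$, $Z$ be the corresponding
projective varieties, of dimensions $n-2$ and $n-1$.

The cone $\hZ$ is $\C^n$ or $\widehat S\times\C^{n-3}$, so it is a
homology manifold. The group $\C^*$ acts freely on it off the origin.
Thus $\oc_Z(1)$ is a line bundle, and its class $h$ satisfies
$\int_Zh^{n-1}=1$. The forms of any given degree $\geq2$ have no base
point on $Y$ or on $Z$.

\medskip
(ii) {\it The form $F$}. A {\it block} is a form $P(G_1,\dots,G_j)$,
where $j\leq n-2$, the $G_i\in R$ are forms of the same degree
$\geq2$, and $P$ is of one of the following types:
\begin{itemize}
\item {\it linear}: $P=w_1$;
\item {\it Fermat}: $P=w_1^p+\dots+w_j^p$, with $j$ odd, $p$ an odd
prime, and $\deg G_i=p$;
\item {\it quadratic}: $P=w_1w_2+\dots+w_{j-1}w_j$, with $j$ even and
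$\deg G_i$ odd.
\end{itemize}
Let $F$ be a product of blocks. We assume that the primes of its
Fermat blocks are distinct, with product $\Pi$, and that $d:=\deg F$
is prime to $2\Pi$.

The forms $G_i$ of all the blocks define a map $G$ from $\hY-\{0\}$ to
an affine space. We take them general. By Bertini's Theorem, we may
then assume that $G$ is transverse, on finitely many given smooth
varieties over $\hY-\{0\}$, to finitely many given smooth varieties
over that affine space. Set
$$U:=Z-\{z_0F=0\},\qquad g:=F/z_0^d\in\oc^*(U).$$

\medskip
(iii) {\it The variety}. A rational number $\kappa$ is {\it admissible}
if $\frac12<\kappa<\frac12+\frac1d$ and its denominator $b$ is prime
to $2d\Pi$. In this case write $\kappa=\frac12+\frac m{2b}$ and
$m_0:=2b-dm$. Then $b\geq3$, and $m$, $m_0$ are positive integers
prime to $2b$. Define
$$f:=z_0^{m_0}F^m,\qquad \hX:=\{x^2+y^b=f\}\subset\hZ\times\C^2,
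\qquad \deg x=b,\ \deg y=2.$$
The action of $\C^*$ on $\hX-\{0\}$ is free, because over the origin
of $\hZ$ both $x$ and $y$ are nonzero. Let $X=X_\kappa$ be the
quotient. We write $h$ also for the class of $\oc_X(1)$.
\end{notations}

We will deduce Theorem \ref{main} from a more precise statement:

\begin{theorem}\label{precise}
Each $X_\kappa$ is a normal projective variety and a homotopy
$\Proj^n$. Given any values of $s_1,\dots,s_{n-1}$, one can choose $R$
and $F$ so that $X_\kappa$ has these splitting invariants for
infinitely many admissible $\kappa$.
\end{theorem}

\begin{proposition}\label{manifold}
$X$ is a normal l.c.i. variety and a homotopy $\Proj^n$, and $h$
generates $H^2(X)$.
\end{proposition}

\begin{proof}
We check the hypothesis of Lemma \ref{suspension} at a zero of $f$ in
$\hZ=\hY\times\C$. If $z_0=0$, rotating $z_0$ shows that the order of
the monodromy divides $m_0$. If the point lies over the origin of
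$\hY$, the circle action on $\hY$ shows that the order divides $dm$.

At any other zero, consider the blocks which vanish there. For each of
them take the functions $G_1,\dots,G_j$ if these all vanish, and the
single function $P(G_1,\dots,G_j)$ otherwise. By generality, these
functions together define a map $w$ which is submersive, near our
point, on the strata of a Whitney stratification. Up to a unit, $f$ is
a polynomial in $w$.

Now fix one of these blocks and rotate its functions. If they are the
$G_i$ of a quadratic block, rotate only those of odd index. For this
action the polynomial is homogeneous of degree $m$ or $pm$, and the
unit can be absorbed by rescaling the same functions. By the isotopy
lemma $w$ is locally a topological projection. Hence the order of the
monodromy divides $m$ or $pm$.

All these numbers are prime to $2b$, so $\hX$ is a homology manifold.
It is a complete intersection of dimension $n+1$. Its singular points
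lie over ${\rm Sing}\,\hZ$ or in $\{x=y=f=0\}$, hence in codimension
at least two, and so it is normal. Since $\hX-\{0\}$ is a
$\C^*$-bundle over $X$, also $X$ is a normal l.c.i. homology manifold.
By Notations \ref{basic}, (ii), $X$ is a topological manifold, and the
link of the origin in $\hX$ is a simply connected homology sphere.
This link is the circle bundle of $h$, up to sign. Therefore $X$ is
simply connected, with $H^\bullet(X)=\Z[h]/(h^{n+1})$.
\end{proof}

\begin{proposition}\label{first}
In case {\rm(I)}, $s_1(X)=1$ if and only if $b\equiv\pm3\pmod8$. In
case {\rm(II)}, $s_1(X)=0$ if and only if $b\equiv\pm3\pmod8$.
\end{proposition}

\begin{proof}
Let $\Proj^\circ$ be the open subset of the ambient weighted
projective space over which $\C^*$ acts freely. Then $X$ is the zero
locus of a section of $\nc$ on $\Proj^\circ$, where $\nc=\oc(2b)$ in
case (I) and $\nc=\oc(6)\oplus\oc(2b)$ in case (II).

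Take a $C^\infty$ section $\ell$ of $\oc(1)^{n-1}$ which is transverse
on the strata of $X$. Its zero set on $X$ is a closed oriented surface
$W\subset X_{\rm reg}$. Choose two more sections of $\oc_X(1)$ with no
common zero on $W$. Together with $\ell$ they define a homotopy
equivalence $X\to\Proj^n$, for which $W$ is a transverse preimage of a
line. So $s_1(X)$ is the Arf invariant of the spin structure induced
on $W$ by the spin structure of the virtual bundle $TX-\oc(1)^{n-1}$.

Since ${\rm Sing}\,X$ has real codimension at least $4$ in the
manifold $X$, we have $H^1(X_{\rm reg};\Z/2)=0$. So the latter spin
structure is unique already over $X_{\rm reg}$. It thus comes from the
spin structure of $T\Proj^\circ-\nc-\oc(1)^{n-1}$ given by the square
root $\oc(-r)$ of the determinant. Here $r=(b-3)/2$ in case (I), and
$r=(b-1)/2$ in case (II).

The spin bordism class of $W$ does not change if we deform $\ell$ and
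the equations of $X$, as long as the equations have no zero outside
$\Proj^\circ$. This is a Zariski open condition on the equations.
Hence we may replace $W$ by the smooth algebraic curve
\begin{align*}
\text{(I)}\quad & \{x^2+y^b=z_0^{2b}\}\subset\Proj(1,2,b),\\
\text{(II)}\quad & \{\xi^2=A(y,\eta),\ x^2=B(y,\eta)\}\subset\Proj(2,2,3,b),
\end{align*}
where $A$, $B$ are general binary forms of degrees $3$ and $b$. The
spin structure is now the theta characteristic $\oc_W(r)$, and its Arf
invariant is $h^0(\oc_W(r))$ modulo $2$ (\cite{Atiyah},
\cite{Johnson}).

Counting monomials, in case (I) we find $h^0=\lfloor(b+1)/4\rfloor$.
In case (II) we find $h^0=a+1$ if $b=4a+1$, and $h^0=a$ if $b=4a+3$.
\end{proof}

For $j$ even, $2\leq j\leq n-2$, let $Z^{\rm lin}_j\subset Z$ be the
$j$-dimensional section by general linear forms. Denote by $e_j(F)$
the topological Euler characteristic of $U\cap Z^{\rm lin}_j$.

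\begin{proposition}\label{odd}
Assume $b\equiv\pm3\pmod8$. For $k$ odd, $3\leq k\leq n-1$, we have
$s_k(X)\equiv e_{k-1}(F)\pmod2$.
\end{proposition}

\begin{proof}
Set $c:=n-k\leq n-3$, and let $\ell=(\ell_1,\dots,\ell_c)$ be general
linear forms in the $z_i$. Give $\hX-\{0\}$ its canonical Whitney
stratification, which is invariant under local automorphisms. We claim
that $\ell$ is submersive on the strata along $\{\ell=0\}$.

Where some $z_i$ is nonzero this is Bertini's Theorem. So consider a
point at which all the $z_i$ vanish. If $(x,y)\neq0$, then $\hX$ is
locally $\hZ\times\C$. If $(x,y)=0$, we are in case (II) and
$(\xi,\eta)\neq0$. Then $\hY$ is smooth at the point, the $z_i$ are
part of a coordinate system, and $F\neq0$ by generality. So $\hX$ is
locally $\{x^2+y^b=z_0^{m_0}\}\times\hY$. In both situations, the
tangent space of the stratum maps under $(z_i)$ onto a space
containing a coordinate subspace of dimension $n-3$. A general $\ell$
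is surjective on each such subspace, and this proves the claim.

Let $\sigma$ be the automorphism $y\mapsto e(1/b)y$, and set
$W:=X\cap\{\ell=0\}$. Apply Notations \ref{basic}, (ii), c) to the link
of the origin in $\hX$, with the group $S^1\times\langle\sigma\rangle$.
We obtain a $\sigma$-equivariant tubular neighbourhood of $W$, with
normal bundle $\oc_W(1)^c$, in which $\ell$ is the tautological
section. In particular $W$ is an l.c.i. homology manifold of dimension
$k\geq3$, hence a topological manifold.

Choose a continuous nowhere vanishing section $t$ of $\oc_W(1)^{k+1}$.
Extend it to $X$, constantly along the normal fibres near $W$. Then
$\varphi=(\ell:t):X\to\Proj^n$ is a homotopy equivalence, transverse
to $\Proj^k$, with preimage $W$. The affine cone over $W$ is a complete
intersection, so its link is $(k-1)$-connected. Hence $W\to\Proj^k$ is
$k$-connected, and the surgery kernel is the lattice $K=H_k(W)$. Let
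$q$ be its quadratic form.

We claim that $q$ is $\sigma$-invariant. Since $W$ has real dimension
$2k$, the sections $t$ and $\sigma^*t$ are homotopic through nowhere
vanishing ones. So $\varphi$ and $\varphi\sigma$ are homotopic through
transverse maps with preimage $W$. Moreover, as $\varphi$ is a homotopy
equivalence, the stable bundle map covering it is unique up to homotopy
and an isomorphism of the target bundle. Such an isomorphism does not
affect $q$, because the framings of spheres in the kernel are
determined by their null-homotopies in $\Proj^k$. Thus
$\varphi|_W$ and $\varphi\sigma|_W$ have the same quadratic form, that
is, $q=q\circ\sigma_*$.

Finally we determine the action of $\sigma$ on $K$. After removing one
point, $W$ maps to $Z^{\rm lin}_{k-1}$ with fibres
$\{x^2+y^b={\rm const}\}$. Outside $U$ the fibre is homeomorphic to
$\C$. Over $U$, its $H^1_c$ contains each nontrivial character of
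$\langle\sigma\rangle$ once, and not the trivial one. So in the
equivariant Euler characteristic of $W$ each nontrivial character has
multiplicity $-e_{k-1}(F)$.

The trivial character has multiplicity $1+\chi(Z^{\rm lin}_{k-1})$.
This equals $k+1$, because the cone over $Z^{\rm lin}_{k-1}$ is the
homology manifold $\C^k$ or $\widehat S\times\C^{k-3}$. The even
cohomology of $W$ accounts for exactly this multiplicity. Hence
$\sigma$ has characteristic polynomial
$(1+t+\dots+t^{b-1})^{e_{k-1}(F)}$ on $K$, and Lemma \ref{arf}
applies.
\end{proof}

\begin{lemma}\label{parity}
Let $Q$ be a general quadratic block in $j$ variables. Then, modulo
$2$, $e_i(FQ)\equiv e_i(F)$ for $i<j$, and $e_j(FQ)\equiv e_j(F)+1$.
\end{lemma}

\begin{proof}
We have $e_i(F)-e_i(FQ)=\chi(U\cap Z^{\rm lin}_i\cap\{Q=0\})$. Euler
characteristics are generically constant in families, so we may choose
the linear section first and $Q$ afterwards. Note that $Z^{\rm lin}_i$
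maps to $Y$.

Divide $U\cap Z^{\rm lin}_i$ into smooth pieces $V=\overline V-B$, with
$\overline V$ smooth and projective over $Z^{\rm lin}_i$ and $B$ a
simple normal crossing divisor. The divisor $D=\{Q=0\}$ on
$\overline V$ is transverse to $B$. If $\dim V<j$ it is smooth. If
$\dim V=j$ its singularities are nodes in $V$, at the common zeros of
$G_1,\dots,G_j$. Therefore
$$\chi(D\cap V)=\int_{\overline V}\frac{[D]}{1+[D]}\,
c\bigl(T_{\overline V}(-\log B)\bigr)\pm\#\{\text{nodes}\}.$$
The integral is even, since $[D]$ is divisible by $2$. The total number
of nodes is $0$ for $i<j$. For $i=j$ it is $(\deg G_1)^j$, which is
odd.
\end{proof}

\begin{proposition}\label{even}
Fix $R$ and $F$. There are a finite set $S$ as in Theorem
\ref{maintech} and rational numbers $C_k$, $J_k(\rho)$, for $k$ even,
$2\leq k\leq n-1$, and $\rho\in S$, with the following properties.
\begin{enumerate}
\item For every admissible $\kappa$,
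$$8s_k(X_\kappa)=C_k+\sum_{\rho\in S}J_k(\rho)N_\rho(\kappa).$$
\item Suppose $F$ has a Fermat block with prime $p$ in $j$ variables,
and let $\frac p2<r<p$. Then $\rho=\frac rp-\frac12$ belongs to $S$,
and with $A_r$ as in Lemma \ref{gcd} we have
$$J_k(\rho)=0\ \text{ for }k<j+1,\qquad J_{j+1}(\rho)=4p^jA_r.$$
\end{enumerate}
\end{proposition}

\begin{proof}
$\bullet$ {\it Reduction to $Z$.}

Let $v\in X$ be the point over the origin of $\hZ$. The fibres of
$X-\{v\}\to Z$ are the curves $\{x^2+y^b={\rm const}\}$. In
$\Proj(1,b,2)$ each of them has a single point at infinity, which is
smooth. Adding these points, we get a projective morphism
$\pi:X'\to Z$, smooth along the section at infinity $E_\infty$. There
is a morphism $\varepsilon:X'\to X$ contracting $E_\infty$ to $v$, and
$\varepsilon^*h=\pi^*h+[E_\infty]$. In particular
$[E_\infty]|_{E_\infty}=-h$. By Notations \ref{basic}, (iv),
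$$[E_\infty]\cap T(X')=\frac h{\tanh h}\cap T(Z).$$
The classes $T(X)$ and $\varepsilon_*T(X')$ differ by a multiple of a
point. Set $c:=n-k\geq1$. By (\ref{splitting}) and Lemma \ref{Lclass},
\begin{equation}\label{reduction}
8s_k(X)+1=\int_Z\tanh(h)^c\cap T[X'\to Z]+\int_Z\tanh(h)^{c-1}\cap T(Z).
\end{equation}
The last term does not depend on $\kappa$.

For $0\leq i\leq n-2$, let $Z_i\subset Z$ be the intersection of
$n-1-i$ general members of $|\oc_Z(2)|$. Expand $\tanh(h)^c$ in powers
of $\tanh(2h)$. By (\ref{virtual}), the first term on the right of
(\ref{reduction}) equals
\begin{equation}\label{expansion}
\sum_{i\leq k-1}\lambda_{k,i}\,\chi_1(\pi^{-1}Z_i),
\qquad\lambda_{k,k-1}=2^{-c},
\end{equation}
where the rational numbers $\lambda_{k,i}$ depend only on $n$, $k$ and
$i$.

\medskip
$\bullet$ {\it Decomposition into characters.}

Set $U_i:=U\cap Z_i$ and $\phi_i(\alpha):=\chi_1(U_i,g^\alpha)$. We
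split $\pi^{-1}Z_i$ into three parts. The section at infinity
contributes $\chi_1(Z_i)$. The affine fibres over $Z_i-U_i$ form a
bijective image of a line bundle, and contribute $-\chi_1(Z_i-U_i)$.

The remaining part is $\{x^2+y^b=g^m\}\subset U_i\times\C^2$. It is the
quotient of $\{x_0^2+y_0^b=1\}\times\{w^{2b}=g\}$ by $\mu_{2b}$, via
$x=w^{bm}x_0$ and $y=w^{2m}y_0$. The $H^2_c$ of the curve contributes
$-\chi_1(U_i)$. Its $H^1_c$ has a basis consisting of the holomorphic
forms $y_0^{a-1}dy_0/x_0$, $1\leq a\leq(b-1)/2$, and their conjugates.
The $a$-th form transforms like $w^{m(b-2a)}$. Since $m$ is odd and
$2a\kappa\equiv ma/b$ modulo $1$, the K\"unneth formula gives
\begin{equation}\label{characters}
\chi_1(\pi^{-1}Z_i)=\sum_{a=1}^{(b-1)/2}
\Bigl(\phi_i\bigl(\tfrac12+2a\kappa\bigr)-
\phi_i\bigl(\tfrac12-2a\kappa\bigr)\Bigr).
\end{equation}

\medskip
$\bullet$ {\it Proof of} (1).

Divide $Y$ into smooth irreducible pieces $Y_\beta$, with $Y_0$ open
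and dense. Choose smooth projective compactifications
$\overline Y_\beta\to Y$ with simple normal crossing boundary. These
choices are made before the forms $G_i$.

For a Fermat polynomial, blowing up the origin of $\C^j$ gives a normal
crossing divisor. The exceptional divisor has multiplicity $p$, and the
strict transform has multiplicity $1$. (If $j=1$, by the exceptional
divisor we mean the origin.) For a quadratic polynomial, blowing up
$\{w_2=w_4=\dots=w_j=0\}$ gives a reduced normal crossing divisor. Pull
these blow-ups back to $\overline Y_\beta$. By generality the result is
smooth, and the total transform of $\{F=0\}$ forms a simple normal
crossing divisor with the boundary.

Now $U=\hY-\{F=0\}$ is a $\C^*$-bundle over $Y-\{F=0\}$. Adding the
zero and infinity sections, we get a normal crossing compactification
$\overline U_\beta\to Z$ of its part over $Y_\beta$. The orders of $g$
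along the boundary components are $0$, $1$, $\pm d$, and the primes
$p$. The order $p$ occurs only on the exceptional divisor $E_{\beta,p}$
of the corresponding block.

By Bertini's Theorem the same is true of
$\overline U_\beta\times_ZZ_i$. By additivity and (\ref{log}), $\phi_i$
is a step function of period $1$, independent of the general $Z_i$ and
of $\kappa$. It jumps only at rational numbers with odd denominator.
Hence
$$\psi_k(t):=\sum_{i\leq k-1}\lambda_{k,i}
\Bigl(\phi_i\bigl(\tfrac12+t\bigr)-\phi_i\bigl(\tfrac12-t\bigr)\Bigr)$$
is an odd step function of period $1$. It vanishes near $0$, and jumps
only at rational numbers with denominator congruent to $2$ modulo $4$.

Let $S$ consist of the jumps of all the $\psi_k$ in $(0,\frac12)$,
together with the points listed in (2). Let $J_k(\rho)$ be the jump of
$\psi_k$ at $\rho$. Away from the jumps,
$\psi_k=\sum_\rho J_k(\rho)\theta_\rho$. Now (1) follows from
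(\ref{reduction}), (\ref{expansion}) and (\ref{characters}).

\medskip
$\bullet$ {\it Proof of} (2).

Let $1\leq r\leq p-1$. Since $p\nmid d$ and the primes are distinct,
only the divisors $E_{\beta,p}$ can produce a jump of $\phi_i$ at
$\alpha=r/p$. The image of $E_{\beta,p}$ in $Z$ has dimension at most
$n-1-j$, and smaller if $\beta\neq0$. So $\phi_i$ does not jump there
for $i<j$, which gives the first assertion.

For $i=j$, the part of $E_{0,p}$ over $Z_j$ consists of
$2^{n-1-j}p^j$ disjoint copies $E$ of $\Proj^{j-1}$, one for each point
of $Z_j\cap\{G_1=\dots=G_j=0\}$. Each has normal bundle $\oc(-1)$, and
meets the rest of the boundary along the Fermat hypersurface $V$.

When $\alpha$ increases through $r/p$, the coefficient of $E$ in
$\lceil\alpha\,{\rm div}\,g\rceil-B$ passes from $r-1$ to $r$. The
coefficient of the component cutting out $V$ stays equal to $0$. By
(\ref{log}), $E$ contributes to the jump the number
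$$\sum_q\chi\bigl(E,\,\Omega^q(\log B)|_E(-r)\bigr)=2A_r.$$
Here we used that $\Omega^q(\log B)|_E$ is an extension of
$\Omega_E^{q-1}(\log V)$ by $\Omega_E^q(\log V)$. So
$\lambda_{j+1,j}\phi_j$ jumps by $2p^jA_r$ at $r/p$. Therefore
$$J_{j+1}\bigl(\tfrac rp-\tfrac12\bigr)=2p^j(A_r+A_{p-r})=4p^jA_r.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
The first assertion is Proposition \ref{manifold}. Let
$s_1,\dots,s_{n-1}$ be the prescribed values.

If $n\geq4$, we restrict to $b\equiv\pm3\pmod8$. We choose case (I) if
$s_1=1$, and case (II) if $s_1=0$. If $n=3$, we choose case (I), with
$b\equiv\pm3$ or $b\equiv\pm1\pmod8$ according as $s_1=1$ or $s_1=0$.
By Proposition \ref{first}, $s_1(X_\kappa)=s_1$.

For each odd $j\leq n-2$ take two Fermat blocks in $j$ variables, all
the primes being distinct. Add a linear block, of such a degree that
the total degree is congruent to $1$ modulo $2\Pi$. Then, for
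$j=2,4,\dots$ up to $n-2$ in turn, add a quadratic block in $j$
variables with $\deg G_i=\Pi$ if $e_j(F)\not\equiv s_{j+1}\pmod 2$.
This does not change $d$ modulo $2\Pi$. By Lemma \ref{parity} and
Proposition \ref{odd}, for the resulting $F$ we have
$s_k(X_\kappa)=s_k$ for all odd $k$. This holds for every admissible
$\kappa$ whose denominator satisfies the chosen condition modulo $8$.

Fix one such $\kappa$. Let $\mathcal A$ be the group generated by the
vectors $\bigl(\frac14J_k(\rho)\bigr)_{k\ {\rm even}}$, $\rho\in S$.
Apply Theorem \ref{maintech} with $M=8d\Pi$, and with $I$ any
subinterval of $(\frac12,\frac12+\frac1d)$. The resulting $\kappa'$ is
admissible and satisfies the same condition modulo $8$. By Proposition
\ref{even}, (1), every element of $\mathcal A$ has the form
$$\bigl(s_k(X_{\kappa'})-s_k(X_\kappa)\bigr)_{k\ {\rm even}}$$
for infinitely many such $\kappa'$. In particular $\mathcal A$ consists
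of integer vectors.

It remains to see that $\mathcal A$ contains all integer vectors. Fix
an even $k$, and let $p$, $p'$ be the primes of the two Fermat blocks
in $k-1$ variables. By Proposition \ref{even}, (2) and Lemma \ref{gcd},
$\mathcal A$ contains a vector whose entries before the $k$-th vanish,
and whose $k$-th entry is a power of $p$. The same holds for $p'$.
Hence it contains such a vector with $k$-th entry equal to $1$. As $k$
varies, these vectors form a basis of the lattice of integer vectors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{precise} and Notations \ref{basic}, (iii), any homotopy
$\Proj^n$ is homeomorphic to $X_\kappa$ for a fixed choice of $R$ and
$F$ and infinitely many admissible $\kappa$. These have infinitely many
distinct denominators $b$. By adjunction, the dualizing sheaf of
$X_\kappa$ is $\oc(b-n-2)$ in case (I) and $\oc(b-n)$ in case (II).
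Since $h$ is the ample generator of $H^2(X_\kappa)$, different values
of $b$ give non-isomorphic varieties.
\end{proof}

\end{document}
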